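\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\ex}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ah}{a_{\mathrm{hom}}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

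\title[Random matrix statistics for random elliptic operators]{Random matrix statistics for elliptic operators with random coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the discrete elliptic operator with i.i.d.\ uniformly elliptic conductances on a cube of side $L$ in dimension $d\ge2$, with Bloch boundary conditions. The law of the conductances is fixed, non-constant, and otherwise arbitrary. We prove that for most quasi-momenta and all small $\delta>0$, the eigenvalues near the energy $L^{-1+\delta}$ have the local statistics of the Gaussian unitary ensemble. The exponent $-1$ is sharp: near $L^{-1-\delta}$ the eigenvalues are deterministic on the scale of their spacing. The proof treats the weak fluctuations of the solution operator, which are controlled by annealed estimates on the Green function, as the entries of a random matrix.
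\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For elliptic equations with random coefficients, the response to a fixed source is well understood. The annealed Green function bounds of Delmotte and Deuschel \cite{DD} were upgraded to all moments by Marahrens and Otto \cite{MO} on the lattice and by Gloria and Marahrens \cite{GM} in the continuum. They imply that a matrix element of the solution operator $(\mu-\nabla\cdot a\nabla)^{-1}$ fluctuates on the scale of the central limit theorem. The law of these fluctuations, left open in \cite{GM}, was identified in \cite{GuM,DGO,AKM}: finitely many matrix elements are asymptotically Gaussian. Duerinckx \cite{D} obtained the corresponding result for eigenvalues of fixed index.

\medskip

In all these works the disorder is a small correction to the homogenized operator. This cannot persist along the spectrum, because the level spacing eventually falls below the size of the fluctuations. Random matrix theory should then take over: it is a long-standing conjecture that disordered media with extended eigenfunctions display Wigner--Dyson statistics. This is proved for mean-field matrices \cite{EY}, for band matrices whose width grows with their size \cite{YY}, and for the Anderson model on long boxes with disorder tending to zero \cite{VV}. We know of no proof for an operator of finite range with fixed disorder on large cubes of $\Z^d$.

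\medskip

This article gives such a result, and locates the energy at which the disorder starts to govern the local statistics. Near a small energy $\mu$, the mean level spacing in a cube of side $L$ is of order $L^{-d}\mu^{1-d/2}$. By the central limit scaling, the disorder couples two plane waves with strength $\mu L^{-d/2}$. The squared ratio of the coupling to the spacing is
\[
n=(L\mu)^d .
\]
We show that the eigenvalues converge to the sine process when $n$ is a small positive power of $L$, see Theorem~\ref{thm:sine}, and that they are frozen when $n$ is a negative power, see Theorem~\ref{thm:frozen}. Both statements hold in every dimension $d\ge2$ and at every ellipticity contrast.

\medskip

Several ideas come from earlier work. The broadening of phonon levels by disorder is studied in the physics literature, see for instance \cite{BL}. Matrix concentration was used to control Born series for the weakly disordered Anderson model by Black, Drogin, and Hern\'andez \cite{BDH}. Counting lattice points after a random shift goes back to Kendall \cite{Ke}. Our reduction ends with a Gaussian matrix of Rosenzweig--Porter type, for which universality results are available \cite{LSY}. Their hypotheses require more regularity of the unperturbed levels than we can provide, so we give a direct argument. It follows the three-step strategy described in \cite{EY} and uses the formula of Br\'ezin, Hikami, and Johansson \cite{BH,J}.

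\section{Statement of the main results}

\subsection{Notation and assumptions on the coefficient field}

Let $d\ge2$, $\lambda\in(0,1)$, and $\T:=(\Z/L\Z)^d$. The edges $e$ of $\T$ carry i.i.d.\ conductances $a(e)\in[\lambda,1]$, whose law does not depend on $L$ and is not a Dirac mass. We write $\ex{\cdot}$ for the expectation. We extend $a$ periodically to $\Z^d$ and set
\[
Hu(x):=\nabla^*a\nabla u(x)=\sum_{y\sim x}a(xy)\big(u(x)-u(y)\big).
\]
For a quasi-momentum $\theta\in[0,1)^d$, let
\[
\cH_\theta:=\{u:\Z^d\to\mathbb C\,:\,u(x+Lm)=e^{2\pi i\theta\cdot m}u(x)\text{ for all }x,m\in\Z^d\},
\]
with scalar product $(u,v):=\sum_{x\in\T}\bar u(x)v(x)$ and norm $\|\cdot\|$. The restriction of $H$ to $\cH_\theta$ is Hermitian, with eigenvalues $E_1(\theta)\le\dots\le E_{L^d}(\theta)$. These are the band functions of the periodized medium.

Let $\ah>0$ be the homogenized coefficient of the i.i.d.\ field on $\Z^d$, which is a scalar by symmetry. Weyl's law for $-\ah\triangle$ gives the density of levels at energy $\mu$,
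\[
\rho:=\tfrac d2\,|B_1|\,(2\pi)^{-d}\,\ah^{-d/2}\,L^d\mu^{d/2-1}.
\]
The \emph{sine process} is the determinantal point process on $\R$ with kernel $\frac{\sin\pi(x-y)}{\pi(x-y)}$. It is the bulk limit of the Gaussian unitary ensemble (GUE). Point processes converge in the vague topology. Limits are taken as $L\uparrow\infty$, and the constants $c,C$ and those implicit in $\lesssim$ and $\sim$ do not depend on $L$ or $\theta$.

\subsection{Sine statistics}

\begin{theorem}\label{thm:sine}
There exists $\delta_0>0$, depending only on $d$, with the following property. Let $0<\delta<\delta_0$ and $\mu=L^{-1+\delta+o(1)}$. Then there are deterministic sets $\Theta_L\subset[0,1)^d$ with $|\Theta_L|\to1$ such that, for every sequence $\theta_L\in\Theta_L$, the point process
\[
\big\{\rho\,(E_j(\theta_L)-\mu)\big\}_{1\le j\le L^d}
\]
converges in law to the sine process.
\qed
\end{theorem}

There is no averaging over the energy or the quasi-momentum: the conductances are the only source of randomness. Their law enters the statement only through $\ah$.

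\subsection{Sharpness of the threshold}

\begin{theorem}\label{thm:frozen}
Let $0<\delta<1$ and $\mu=L^{-1-\delta+o(1)}$. There are deterministic sets $\Theta_L$ with $|\Theta_L|\to1$ and deterministic numbers $t_j=t_j(L,\theta)$ such that, for all $\theta_L\in\Theta_L$ and $t>0$,
\[
\max\big\{|\rho(E_j(\theta_L)-\mu)-t_j|\,:\,|t_j|\le t\ \text{ or }\ \rho|E_j(\theta_L)-\mu|\le t\big\}\to0
\]
in probability (with $\max\emptyset:=0$).
\qed
\end{theorem}

\begin{remark}
The transition takes place at eigenvalues of index $L^{d/2}$, that is, at wavelength $\sqrt L$. We expect Theorem~\ref{thm:sine} to hold well beyond the small range $\delta<\delta_0$, and orthogonal statistics to hold for $\theta=0$. We prove neither, and we make no claim on the spectral type in infinite volume.
\qed
\end{remark}

\section{Structure of the proofs and auxiliary results}

From now on $\mu$ is as in one of the two theorems, and operators act on $\cH_\theta$ unless stated otherwise. We write $X\prec Y$ if, for all $\e,p>0$ and $L$ large, the event $|X|>L^\e Y$ has probability at most $L^{-p}$, uniformly in all free indices. For deterministic $X$ this means $|X|\le L^{o(1)}Y$. The random quantities below are also surely bounded by a power of $L$, so such estimates pass to moments. We write $O(L^{-\infty})$ for a term that is $O(L^{-p})$ for all $p$. Set
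\[
k:=(\mu/\ah)^{1/2},\qquad h:=\frac{2\pi}{kL},\qquad n:=(L\mu)^d,\qquad\kappa:=4\mu^2\rho,
\]
so that
\begin{equation}\label{scal}
\mu\rho=\tfrac d2|B_1|h^{-d},\qquad \kappa^2\sim nL^d\mu^2 .
\end{equation}
The plane waves $e_\zeta(x):=L^{-d/2}e^{ik\zeta\cdot x}$, for $\zeta\in\cL_\theta:=h(\Z^d+\theta)\cap[-\frac\pi k,\frac\pi k)^d$, form an orthonormal basis of $\cH_\theta$.

\medskip

We start with the Lipschitz estimate provided by the annealed Green function bounds.

\begin{lemma}\label{lem:lip}
There is a deterministic $M$ with $(\log L)^2\le M=L^{o(1)}$ such that, outside an event of probability $O(L^{-\infty})$, every bounded function $u$ on $\Z^d$ satisfies
\[
\|\nabla u\|_\infty\le M\big(\mu^{1/2}\|u\|_\infty+\mu^{-1/2}\|Hu\|_\infty\big).
\]
\qed
\end{lemma}

Let $b$ be the moving average over the cube $\{|x|_\infty\le M^{-2}\mu^{-1/2}\}$, and write $be_\zeta=\hat b(\zeta)e_\zeta$. Then $\hat b\to1$ locally uniformly, and
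\begin{equation}\label{b}
0\le1-b^2\lesssim \frac{H}{M^4\mu},\qquad \|(1-b^2)u\|_\infty\lesssim\frac{\|\nabla u\|_\infty}{M^2\mu^{1/2}},\qquad\int_{[-\frac\pi k,\frac\pi k)^d}\hat b^2\lesssim M^{2d}.
\end{equation}
We define
\[
T:=H+\mu-2\mu(1-b^2),\qquad K:=\kappa\Big(\frac1{2\mu}-bT^{-1}b\Big),\qquad W:=K-\ex K .
\]
By \eqref{b},
\begin{equation}\label{T}
(1-CM^{-4})(H+\mu)\le T\le H+\mu .
\end{equation}
If $b$ were the identity, $K$ would be an affine function of the massive Green operator. The averaging removes the high frequencies carried by the corrector.

For a Hermitian matrix $A$, let $\cN_A(t)$ be the number of its eigenvalues below $t$. We write $A\approx A'$ if there are integers $m$ and numbers $\e\to0$ such that, with probability $1-o(1)$,
\[
\cN_{A'}(t-\e)\le\cN_A(t)-m\le\cN_{A'}(t+\e)\qquad\text{for all }|t|\le1/\e .
\]
This is an equivalence relation, and it preserves convergence in law of the eigenvalue process. The min-max principle and the monotonicity of $t\mapsto t\pm\e(|t|+1)$ give the following criterion:
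\begin{equation}\label{crit}
\big\|(|A|+1)^{-\frac12}X(|A|+1)^{-\frac12}\big\|\to0\text{ in probability}\ \Longrightarrow\ A+X\approx A\text{ with }m=0 .
\end{equation}

\begin{lemma}\label{lem:mean}
\begin{itemize}
\item[(i)] We have $\rho(H-\mu)\approx K$ with $m=0$.
\item[(ii)] We have $\ex Ke_\zeta=D(\zeta)e_\zeta$, where $D$ is real, even, and independent of $\theta$, and $D(\zeta)\ge\mu\rho$ for $|\zeta|\ge C$. Moreover $D=2\mu\rho\,\Phi/(2+\Phi)$, where $\Phi$ is holomorphic and converges uniformly to $\zeta\cdot\zeta-1$ on each bounded part of a fixed strip $|\im\zeta|<c$.\qed
\end{itemize}
\end{lemma}

The next lemma contains the fluctuation estimates. Item (ii) is the central limit scaling of \cite{MO,GM}, and item (iii) is its version in operator norm.

\begin{lemma}\label{lem:fluct}
\begin{itemize}
\item[(i)] Changing $a(e)$ by $t$ changes $K$ by $\kappa t\beta\,r_er_e^*$, where $\beta\sim1$ and $r_e^*f:=(\nabla T^{-1}bf)(e)$. We have $\sum_e|r_e^*f|^2\lesssim\mu^{-1}\|f\|^2$. On the good event of Lemma~\ref{lem:lip} we also have $|r_e^*f|\lesssim M\mu^{-1/2}\|bf\|_\infty$ for all $e$ and $f$.
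\item[(ii)] For deterministic $f,g$ we have $(f,Wg)\prec(nL^d)^{1/2}\|f\|\|bg\|_\infty$.
\item[(iii)] If $Ae_\zeta=A_\zeta e_\zeta$ with deterministic $A_\zeta>0$, then $\|AWA\|^2\prec n\|A\|^2\sum_\zeta A_\zeta^2\hat b(\zeta)^2$.
\item[(iv)] If $f$ vanishes outside $U\subset\T$, then changing the conductances at distance larger than $\ell:=M\mu^{-1/2}$ from $U$ changes $(f,Kg)$ by $O(L^{-\infty})\|f\|\|g\|$.\qed
\end{itemize}
\end{lemma}

Set $W_{\zeta\zeta'}:=(e_\zeta,We_{\zeta'})$ and $s(\zeta,\zeta'):=\ex{|W_{\zeta\zeta'}|^2}=s(\zeta',\zeta)$. Translating $a$ by $x$ multiplies $W_{\zeta\zeta'}$ by $e^{ik(\zeta-\zeta')\cdot x}$. By stationarity,
\begin{equation}\label{mom}
\ex{W_{\zeta_1\zeta_2}W_{\zeta_3\zeta_4}}=0\qquad\text{unless}\quad\zeta_1-\zeta_2+\zeta_3-\zeta_4\in\tfrac{2\pi}k\Z^d .
\end{equation}

\begin{lemma}\label{lem:var}
\begin{itemize}
\item[(i)] On $\cL_\theta$ we have $s(\zeta,\zeta')\prec n\hat b(\zeta')^2$ and
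\[
|s(\zeta,\zeta')-s(\tilde\zeta,\zeta')|\prec\big(n\hat b(\zeta')^2+O(L^{-\infty})\big)|\zeta-\tilde\zeta| .
\]
\item[(ii)] For each $\zeta\in\cL_\theta$ with $\frac12\le|\zeta|\le2$ there is a holomorphic function $g_\zeta$ on the strip $|\im\zeta'|<c$ such that $|g_\zeta|\lesssim1$, $|g_\zeta(\zeta)|\gtrsim1$, and $s(\zeta,\zeta')\ge n|g_\zeta(\zeta')|^2$ for all $\zeta'\in\cL_\theta$.\qed
\end{itemize}
\end{lemma}

We now select the quasi-momenta. In the setting of Theorem~\ref{thm:sine} we have $n=L^{d\delta+o(1)}$, and we set
\[
N:=n^8,\qquad\Omega:=\{\zeta\in B_2:|D(\zeta)|\le8N\},\qquad J:=\{\zeta\in\cL_\theta:|D(\zeta)|\le N\}.
\]
Let $\nu:=h^{-d}|\nabla D|^{-1}dS$ on the surface $\{D=0\}\cap B_2$. By Lemma~\ref{lem:mean} and \eqref{scal}, this surface converges smoothly to the unit sphere, and $\nu$ to the uniform probability measure.

\begin{lemma}\label{lem:theta}
There are sets $\Theta_L$ with $|\Theta_L|\to1$ such that, for $\theta\in\Theta_L$:
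\begin{itemize}
\item[(i)] $\sum_{\zeta\in\cL_\theta}\hat b(\zeta)^2/(|D(\zeta)|+1)\prec1$.
\end{itemize}
In the setting of Theorem~\ref{thm:sine}, with $\delta_0(d)$ small enough, the following also hold for some $c_0\in(0,\frac12]$.
\begin{itemize}
\item[(ii)] Let $n\le\eta\le2N$. Let $f$ be a function on $\Omega\times\R$ that vanishes for $|t|\ge\eta$ and satisfies $|f|\le1$ and $|f(\zeta,t)-f(\zeta',t')|\le|\zeta-\zeta'|+|t-t'|/\eta$. Then
\[
\Big|\sum_{\zeta\in\cL_\theta\cap\Omega}f(\zeta,D(\zeta))-\iint f\,d\nu\,dt\Big|\le n^{-c_0}\eta .
\]
\item[(iii)] If $\zeta_1,\dots,\zeta_4\in J$ and $\zeta_1-\zeta_2+\zeta_3-\zeta_4=0$, then $\zeta_1=\zeta_2$ or $\zeta_1=\zeta_4$.\qed
\end{itemize}
\end{lemma}

By \eqref{mom} and (iii), the off-diagonal entries of $W$ indexed by $J$ are uncorrelated. The proof of Theorem~\ref{thm:sine} reduces $K$ to this block, replaces the block by a Gaussian matrix, and concludes with the following proposition. We write $\|\cdot\|_\Lip$ for the sum of the supremum norm and the Lipschitz constant.

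\begin{proposition}\label{prop:gauss}
Let $n\uparrow\infty$, $(\log n)^2\le\Lambda=n^{o(1)}$, and $c_1>0$. For each $n$ let there be given a set $\Omega\subset\R^d$ with a measure $\nu$ of mass $1+o(1)$, finitely many points $\zeta_j\in\Omega$, levels $D_j\in[-n^8,n^8]$, a real function $\sigma$ on $\Omega$, and a symmetric function $S\ge0$ on $\Omega^2$. Assume:
\begin{itemize}
\item[(A1)] $\sum_j(|D_j|+1)^{-1}\le\Lambda$.
\item[(A2)] For each fixed $p$ and $n$ large, all complex functions $g,\alpha$ on $\Omega$ with $\|g\|_\Lip\le\Lambda^p$, $\|\alpha\|_\Lip\le\Lambda^pn$, and $\im\alpha\ge\Lambda^{-p}n$ satisfy
\[
\Big|\sum_j\frac{g(\zeta_j)}{D_j-\alpha(\zeta_j)}-i\pi\int g\,d\nu\Big|\le n^{-c_1}.
\]
\item[(A3)] $\|S\|_\Lip+\|\sigma\|_\Lip\le\Lambda n$, and $\int(S(\zeta,\cdot)-\sqrt n)_+\,d\nu\ge n/\Lambda$ for all $\zeta\in\Omega$.
\item[(A4)] For all $i$, $\sum_{j:\,S(\zeta_i,\zeta_j)\le\sqrt n}(|D_j|+n)^{-1}\le n^{-c_1}$.
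\end{itemize}
Let $Z$ be a Hermitian matrix with deterministic diagonal $|Z_{jj}|\le\Lambda\sqrt n$, whose entries $Z_{ij}$, $i<j$, are independent circular complex Gaussians of variance $S(\zeta_i,\zeta_j)$. Then the eigenvalues of $\diag(D_j-\sigma(\zeta_j))+Z$ converge in law to the sine process.
\qed
\end{proposition}

Finally we recall the matrix Efron--Stein inequality \cite[Theorem~4.2]{PMT}. Let $X$ be a bounded centered Hermitian matrix that is a function of $a$, let $X^e$ be obtained by resampling $a(e)$, and let $V:=\sum_e\ex{(X-X^e)^2\,|\,a}$. Then $\ex{\tr X^{2p}}\le C_p\ex{\tr V^p}$ for all integers $p\ge1$. Since the dimension is at most $L^d$,
\begin{equation}\label{ES}
\|V\|\prec v\quad\Longrightarrow\quad\|X\|\prec\sqrt v\qquad\text{for deterministic }v .
\end{equation}
We also apply this to the real and imaginary parts of scalars.

\section{Proofs of the main results}

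Let $\theta\in\Theta_L$. We identify $D$ with the diagonal operator $\ex K$ and set $A_\eta:=(|D|+\eta)^{-1/2}$. Lemmas~\ref{lem:fluct}(iii) and~\ref{lem:theta}(i) give
\begin{equation}\label{AWA}
\|A_\eta WA_\eta\|\prec(n/\eta)^{1/2}\qquad\text{for }\eta\ge1 .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:frozen}}

Here $n=L^{-d\delta+o(1)}$. By \eqref{AWA} with $\eta=1$, by \eqref{crit}, and by Lemma~\ref{lem:mean}(i), we have $\rho(H-\mu)\approx K\approx D$ with $m=0$. The theorem follows, with $t_j$ the ordered values of $D$ on $\cL_\theta$.

\subsection{Proof of Theorem~\ref{thm:sine}}

Let $P$ be the projection onto the span of $\{e_\zeta\}_{\zeta\in J}$ and let $Q:=1-P$. By Lemma~\ref{lem:theta}(i), $|J|\prec N$. We split the proof into five steps.

\step{1} Reduction to the resonant modes.

\noindent By \eqref{AWA} with $\eta=N$, for $|t|\le n$ and on the range of $Q$,
\begin{equation}\label{QKQ}
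Q(K-t)Q=|D|^{\frac12}\big(\operatorname{sgn}D+X_t\big)|D|^{\frac12},\qquad\|X_t\|\prec(n/N)^{\frac12},\qquad\||D|^{-\frac12}QWP\|\prec n^{\frac12}.
\end{equation}
With probability $1-O(L^{-\infty})$ this operator is therefore invertible for all such $t$, with $m:=\#\{\zeta\in\cL_\theta:D(\zeta)<-N\}$ negative eigenvalues. Consider the Schur complement
\[
F_t:=PKP-PWQ\,\big(Q(K-t)Q\big)^{-1}QWP .
\]
Additivity of inertia gives $\cN_K(t)=m+\cN_{F_t}(t)$. By \eqref{QKQ}, $\|(Q(K-t)Q)^{-1}QWP\|^2\prec n/N$, so the resolvent identity yields $\|F_t-F_0\|\prec|t|n/N$. Hence $K\approx F_0$.

\step{2} Proof that
\begin{equation}\label{F}
F_0=F+X,\qquad F:=P(D-\sigma+W)P,\qquad\max_{\zeta,\zeta'\in J}|X_{\zeta\zeta'}|\prec n^{3/2}N^{-1/2},
\end{equation}
where $\sigma$ is the diagonal operator with entries $\sig(\zeta)$ defined by
\providecommand{\sig}{\sigma}%
\[
\sigma(\zeta):=\sum_{\zeta'\in\cL_\theta\setminus J}\frac{s(\zeta,\zeta')}{D(\zeta')},\qquad\zeta\in\cL_\theta .
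\]

\noindent Let $Y:=PWQD^{-1}QWP$. By \eqref{QKQ}, $\|F_0-PKP+Y\|\prec n(n/N)^{1/2}$. By \eqref{mom}, $\ex Y=P\sigma P$. It remains to bound the fluctuations of $Y_{\zeta\zeta'}$.

Resampling $a(e)$ changes $W$ by $c_er_er_e^*$ with $|c_e|\lesssim\kappa$. The change of $Y_{\zeta\zeta'}$ consists of two terms linear in $c_e$ and one quadratic term. One linear term is bounded by $C\kappa|r_e^*e_\zeta||r_e^*v|$, where $v:=QD^{-1}QWe_{\zeta'}$ satisfies $\|v\|^2\prec n/N$. The other is symmetric. By Lemma~\ref{lem:fluct}(i) and \eqref{scal},
\[
\sum_e\kappa^2|r_e^*e_\zeta|^2|r_e^*v|^2\prec\kappa^2\mu^{-2}L^{-d}\|v\|^2\prec n^2/N .
\]
By Lemmas~\ref{lem:fluct}(i) and~\ref{lem:theta}(i), the quadratic term is bounded by
\[
C\kappa^2|r_e^*e_\zeta||r_e^*e_{\zeta'}|\sum_{\zeta''\notin J}\frac{|r_e^*e_{\zeta''}|^2}{|D(\zeta'')|}\prec\kappa^2\mu^{-2}L^{-2d}\sim nL^{-d}.
\]
Its squares thus sum to $\prec n^2L^{-d}\le n^2/N$. By \eqref{ES}, $Y_{\zeta\zeta'}-\ex{Y_{\zeta\zeta'}}\prec nN^{-1/2}$, and \eqref{F} follows. We also record that, by Lemmas~\ref{lem:var}(i) and~\ref{lem:theta}(i),
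\begin{equation}\label{sig}
\|\sigma\|_\Lip\prec n\qquad\text{on }\cL_\theta .
\end{equation}

\step{3} Proof that $F_0\approx F$.

\noindent The error $X$ need not be small in operator norm, so we use \eqref{crit}. We work on the range of $P$ and set $A:=A_{n^2}$. By \eqref{AWA} and \eqref{sig}, $\|A(W-\sigma)A\|\prec n^{-1/2}$. For $\eta\ge n^2$, a Neumann series then gives
\[
(F-i\eta)^{-1}=|D-i\eta|^{-\frac12}\,O(1)\,|D-i\eta|^{-\frac12},
\]
so that $\im(F-i\eta)^{-1}\lesssim A^2$. We sum this over dyadic $\eta$ between $n^2$ and a power of $L$ that bounds $\|F\|$, and obtain
\[
(|F|+1)^{-1}\le n^2(|F|+n^2)^{-1}\lesssim n^2(\log L)A^2 .
\]
Consequently, by \eqref{F} and Lemma~\ref{lem:theta}(i),
\[
\big\|(|F|+1)^{-\frac12}X(|F|+1)^{-\frac12}\big\|\prec n^2\|AXA\|_\HS\prec n^{7/2}N^{-1/2}\tr(PA^2)\prec n^{-1/2}.
\]

\step{4} Gaussian replacement.

\noindent Let $Z$ be the centered Gaussian Hermitian matrix with the same covariances as $PWP$. For real $\varphi\in C_c^\infty(\R)$, set $\Psi(Y):=\exp\big(i\tr\varphi(P(D-\sigma)P+Y)\big)$. We claim that
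\begin{equation}\label{clt}
\ex{\Psi(PWP)}-\ex{\Psi(Z)}\to0 .
\end{equation}
By the Fourier representation of $\varphi$ and Duhamel's formula, the first three derivatives of $\Psi$ are $O(|J|^3)$ with respect to the Hilbert--Schmidt norm.

Partition $\T$ into $q\sim(L/\ell)^d\ge L^{d/2-o(1)}$ boxes $U$ with sides between $\ell$ and $2\ell$. Let $Y_U$ be the conditional expectation of the Hermitian part of $P1_UWP$, given the conductances within distance $\ell$ of $U$. By Lemma~\ref{lem:fluct}(iv), $PWP=Y+O(L^{-\infty})$ with $Y:=\sum_UY_U$. By Lemma~\ref{lem:fluct}(ii) with $f=1_Ue_\zeta$, we have $\ex{\|Y_U\|_\HS^3}\prec(|J|^2n/q)^{3/2}$. The $Y_U$ are centered, and each shares conductances with a bounded number of others, which we call its neighbors.

Take $Z$ independent of $a$ and differentiate $\ex{\Psi(\sqrt tY+\sqrt{1-t}Z)}$ in $t$. In the term containing $Z$ we integrate by parts. In the term containing $Y_U$ we Taylor expand around the sum from which $U$ and its neighbors are removed. To factor the expectation of the resulting term in $Y_U\otimes Y_{U'}$, we also remove the neighbors of $U'$. The second-order terms cancel up to $O(L^{-\infty})$, since the covariances match. The LHS of \eqref{clt} is therefore
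\[
\prec|J|^3\,q\,(|J|^2n/q)^{3/2}\prec n^{50}q^{-1/2},
\]
which tends to zero if $\delta_0\le\frac1{200}$.

\step{5} Verification of the assumptions of Proposition~\ref{prop:gauss}.

\noindent By \eqref{mom} and Lemma~\ref{lem:theta}(iii), the entries of $Z$ above the diagonal are independent circular Gaussians of variance $s(\zeta,\zeta')$, and they are independent of the diagonal. The diagonal is $\prec\sqrt n$, and we condition on it. We enumerate $J=\{\zeta_j\}$ and set $D_j:=D(\zeta_j)$. Using Lemma~\ref{lem:var}(i) and \eqref{sig}, we extend $\sigma$ to $\R^d$, and $s$ to a symmetric function $S\ge0$ on $\R^d\times\R^d$, with Lipschitz norms $\prec n$. We take $\Lambda=L^{o(1)}$ large enough.

Assumption (A1) is Lemma~\ref{lem:theta}(i).

For (A2), we replace the indicator of $[-N,N]$ by an even cut-off that varies on the scale $n^{-c_0/2}N$. By Lemma~\ref{lem:theta}(ii) this costs $\prec n^{-c_0/2}$. We then split $g(\zeta)/(t-\alpha(\zeta))$ by a dyadic partition of unity in $t$, starting at the scale $n$, and apply Lemma~\ref{lem:theta}(ii) to each piece. The total error is $\prec n^{-c_0/2}$. We conclude with $\int_{-N}^N(t-\alpha)^{-1}dt=i\pi+O(|\alpha|/N)$.

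For (A3), Lemma~\ref{lem:var}(ii) and the Lipschitz bound give $S(\zeta,\zeta)\gtrsim n$ on $\Omega$. Hence $S(\zeta,\cdot)\gtrsim n$ on a ball of radius $L^{-o(1)}$ around $\zeta$. Since $\Omega$ lies within $O(Nh^d)$ of the support of $\nu$, this ball has measure $L^{-o(1)}$.

For (A4), fix $i$ and write $g:=g_{\zeta_i}$. By the implicit function theorem, the support of $\nu$ is $\{R(\omega)\omega:|\omega|=1\}$, where $R$ is holomorphic and tends to $1$ in a fixed complex neighborhood of the sphere. Let $\omega(t)$ be a great circle with $\omega(0)=\zeta_i/|\zeta_i|$. The function $t\mapsto g(R(\omega(t))\omega(t))$ is holomorphic and bounded in a fixed strip, and its modulus at $t=0$ is $\gtrsim1$. By Cartan's lemma \cite[Lecture~11]{Le}, its modulus is below $\e$ only on a subset of $[-\pi,\pi]$ of measure $\lesssim\e^c$. Integrating over the great circles gives
\[
\nu\{|g|\le\e\}\lesssim\e^c .
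\]
If $S(\zeta_i,\zeta_j)\le\sqrt n$, then $|g(\zeta_j)|\le n^{-1/4}\le\e:=n^{-c_0/2}$. We apply Lemma~\ref{lem:theta}(ii) to $\min\{1,(2-|g|/\e)_+\}$ times a cut-off in $t$. The number of such $j$ with $|D_j|\le\eta$ is then $\lesssim(\e^c+n^{-c_0/2})\eta$ for $n\le\eta\le N$. Summing over dyadic $\eta$ gives (A4).

\medskip

By Proposition~\ref{prop:gauss} and \eqref{clt}, the eigenvalues of $F$ converge in law to the sine process. Since $\rho(H-\mu)\approx K\approx F_0\approx F$, the theorem is proved.

\section{Proof of Proposition~\ref{prop:gauss}}

Let $A:=\diag(D_j-\sigma(\zeta_j))+Z$ and $G(z):=(A-z)^{-1}$. Fix $0<\tau<\frac15\min\{c_1,1\}$. By (A1) the dimension is at most $2\Lambda n^8$. We may therefore assume that $\|A\|=o(n^9)$.

\step{1} Proof that, with probability $1-o(1)$, for all $z$ with $|\re z|\le n$ and $\im z\ge n^\tau$,
\begin{equation}\label{ll}
|G_{jj}(z)|\lesssim\frac{\Lambda^2}{|D_j|+n}\quad\text{for all }j,\qquad\text{and}\qquad\tr G(z)=i\pi+o(1)\quad\text{if }\im z\le n .
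\end{equation}

\noindent Write $\eta=\im z$. The claim is trivial for $\eta\ge n^9$. Set
\[
\Gamma(\zeta):=\pi\int S(\zeta,\cdot)\,d\nu,\qquad\Sigma(\zeta):=\sum_lS(\zeta,\zeta_l)G_{ll},\qquad\alpha:=\sigma+z+\Sigma,
\]
and $\bar G_j:=(D_j-\sigma(\zeta_j)-z-i\Gamma(\zeta_j))^{-1}$. By (A3), $n/\Lambda\le\Gamma\lesssim\Lambda n$, so that $|\bar G_j|\lesssim\Lambda^2/(|D_j|+n)$.

Let $G^{(j)}$ be the resolvent of the minor without the index $j$. We use the Hanson--Wright inequality \cite{RV} and a union bound over a polynomially fine net of values of $z$. With probability $1-o(1)$, for all $j$ and all $z$ under consideration,
\[
\Big|\sum_{l,m\ne j}Z_{jl}G^{(j)}_{lm}Z_{mj}-\sum_{l\ne j}S(\zeta_j,\zeta_l)G^{(j)}_{ll}\Big|\lesssim\Lambda^2n\|G^{(j)}\|_\HS .
\]
Recall that $G_{ll}-G_{ll}^{(j)}=G_{lj}G_{jl}/G_{jj}$ and $\sum_l|G_{jl}|^2=\sum_l|G_{lj}|^2=\eta^{-1}\im G_{jj}$. Schur's formula then gives
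\begin{equation}\label{schur}
\frac1{G_{jj}}=D_j-\alpha(\zeta_j)+\e_j,\qquad|\e_j|\lesssim\Lambda^2n\,\eta^{-\frac12}\Big(1+\sum_l|G_{ll}|\Big)^{\frac12}+\Lambda\sqrt n .
\end{equation}

The rest of the step is deterministic. We fix $\re z$ and propagate downwards in $\eta$ the property
\begin{equation}\label{ind}
|G_{jj}|\le2|\bar G_j|\quad\text{for all }j,\qquad\im\alpha\ge\frac n{2\Lambda}\quad\text{on }\Omega .
\end{equation}
It holds for $\eta=n^9$. Assume it holds at a height in $[\eta,2\eta]$. Since $|\partial_\eta G_{jj}|\le\eta^{-1}\im G_{jj}$, the quantities $|G_{jj}|$ and $\im G_{jj}$ change by at most a factor $2$ in between. At height $\eta$ we thus have
\[
\sum_l|G_{ll}|\lesssim\Lambda^3,\qquad\|\Sigma\|_\Lip\lesssim\Lambda^4n,\qquad\im\alpha\ge\frac n{4\Lambda},\qquad|\e_j|\le\Lambda^Cn^{1-\tau/2}.
\]
If $\eta\ge\Lambda^5n$, then $\Sigma$, $\Gamma$, and $\e_j$ are $o(\eta)$, and \eqref{schur} gives \eqref{ind}. If $\eta\le\Lambda^5n$, then \eqref{schur} gives
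\[
G_{jj}=\frac{1+O(\Lambda^Cn^{-\tau/2})}{D_j-\alpha(\zeta_j)} .
\]
We sum this using (A1) and (A2), with $g=S(\zeta,\cdot)/n$ and with $g=1$. This yields $\Sigma=i\Gamma+O(\Lambda^Cn^{1-\tau/2})$ and $\tr G=i\pi+o(1)$. Inserting the first relation into \eqref{schur} gives \eqref{ind} again. This proves \eqref{ll}.

\step{2} Creation of a GUE component.

\noindent Let $t:=n^{2\tau}\le\sqrt n$ and $S_{ij}:=S(\zeta_i,\zeta_j)$. Let $X$ be a centered Gaussian Hermitian matrix independent of $A$, with independent entries. Its off-diagonal entries are circular with variance $(t-S_{ij})_+$, and its diagonal entries have variance $t$. We claim that $A+X\approx A$.

Let $B:=(|A|+1)^{-1}$. Then $B\lesssim\sum_\eta\im G(i\eta)$, where the sum runs over dyadic $\eta\in[1,n^9]$. Since $\eta\mapsto\eta\im G_{jj}(i\eta)$ is increasing, \eqref{ll} gives $B_{jj}\le\Lambda^Cn^\tau/(|D_j|+n)$. By (A1) and (A4), the conditional expectation of $\|B^{1/2}XB^{1/2}\|_\HS^2$ given $A$ is
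\[
\sum_{i,j}\ex{|X_{ij}|^2}B_{ii}B_{jj}\le\Lambda^Cn^{4\tau}(n^{-1}+n^{-c_1})\to0 .
\]
The claim follows from \eqref{crit}.

The matrix $A+X$ has the law of $V+\sqrt t\,X'$. Here $X'$ is a GUE matrix with entries of variance one, and $V$ is an independent matrix defined like $A$, with $S$ replaced by $(S-t)_+$. Step~1 only used (A1), (A2), the Lipschitz bounds, and $\Gamma\ge n/\Lambda$. By (A3) it therefore applies to $V$.

We condition on $V$ in the corresponding good event. Let $v_j$ be its eigenvalues and $m(z):=\sum_j(v_j-z)^{-1}$. Then $m=i\pi+o(1)$ in the region of \eqref{ll}. Moreover $\#\{j:|v_j|\le\eta\}\le2\eta\im m(i\eta)\lesssim\Lambda^3\eta$ for $\eta\ge n^\tau$. Hence
\begin{equation}\label{far}
|m(z)|\le\Lambda^C\qquad\text{whenever }\im z\gtrsim|z|\gtrsim n .
\end{equation}

\step{3} Convergence of the correlation kernel.

\noindent By \cite{BH,J}, the eigenvalues of $V+\sqrt tX'$ form a determinantal process with kernel
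\[
\mathcal K(x,y)=\frac{e^{(y^2-x^2)/2t}}{(2\pi i)^2t}\int dw\oint dz\;\frac{e^{f(w)-f(z)+(zx-wy)/t}}{w-z},\qquad f(z):=\frac{z^2}{2t}+\sum_j\log(z-v_j).
\]
Here $z$ encircles the $v_j$ counterclockwise, and $w$ runs upwards on a vertical line that does not meet the $z$-contour. We take $x,y$ in a fixed bounded set.

We have $f'(z)=z/t-m(z)$. By Rouch\'e's theorem, $f'$ has a zero $z_0=(i\pi+o(1))t$. We move the $w$-contour to the line $\re w=\re z_0$. We move the $z$-contour to $\mathcal C\cup\overline{\mathcal C}$, where $\mathcal C:=\{z_0+u+\frac i2|u|:u\in\R\}$. The pole at $z=w$ contributes
\[
\frac{e^{(y^2-x^2)/2t}}{2\pi it}\int_{\bar z_0}^{z_0}e^{w(x-y)/t}dw=\frac{\sin\pi(x-y)}{\pi(x-y)}+o(1).
\]
It remains to show that the double integral over the new contours is $o(1)$. By symmetry it suffices to estimate $\re f$ in the upper half-plane.

On $\mathcal C$, and on the part of the vertical line where $\im z\ge\frac12\im z_0$, we have
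\[
|m(z)-m(z_0)|\le\frac{|z-z_0|}{10t} .
\]
For $|z|\le n/4$ this follows from Cauchy's estimate $m'=o(1/t)$, and for $|z|\ge n/4$ from \eqref{far}. On these curves, therefore,
\[
\Big|f(z)-f(z_0)-\frac{(z-z_0)^2}{2t}\Big|\le\frac{|z-z_0|^2}{20t} .
\]
Since $\re(z-z_0)^2=\frac35|z-z_0|^2$ on $\mathcal C$, this gives
\[
\re f(z)-\re f(z_0)\ge\frac{c|z-z_0|^2}t\quad\text{on }\mathcal C,\qquad\re f(w)-\re f(z_0)\le-\frac{c|w-z_0|^2}t
\]
for $w$ on the vertical line with $\im w\ge\frac12\im z_0$.

The second inequality extends to $0\le\im w\le\frac12\im z_0$. Indeed, the derivative of $\re f$ along the line is $\im w\,(\sum_j|w-v_j|^{-2}-1/t)$. The bracket decreases in $\im w$ and vanishes at $z_0$, so $\re f$ increases between the real axis and $z_0$.

The contours cross transversally at $z_0$ and $\bar z_0$. The double integral, with its prefactor, is thus bounded by
\[
\frac Ct\iint_{\R^2}\frac{e^{-c(u^2+v^2)/t}}{|u|+|v|}\,du\,dv\lesssim t^{-1/2}.
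\]
Hence $\mathcal K$ converges locally uniformly to the sine kernel, uniformly over the good event. The eigenvalues of $A+X$ converge in law to the sine process, and by Step~2 so do those of $A$.

\section{Proofs of the auxiliary results}

\subsection{Proof of Lemma~\ref{lem:lip}}

We use the following result \cite[Lemma~1 and Theorem~1]{MO}. For i.i.d.\ conductances in $[\lambda,1]$ on $\Z^d$, $d\ge2$, the gradient $g:=\nabla G(e,\cdot)$ of the Green function, which solves $Hg=\nabla^*\delta_e$, satisfies for all $p<\infty$
\[
\ex{|g(y)|^p}^{1/p}\lesssim_p(1+|y-e|)^{1-d},\qquad\ex{|\nabla g(e')|^p}^{1/p}\lesssim_p(1+|e'-e|)^{-d}.
\]
Fix $e$ and let $r:=\mu^{-1/2}\ll L$. We apply this to an i.i.d.\ field that coincides with $a$ on $B_{4r}(e)$.

Let $\chi$ be a cut-off for $B_r(e)$ in $B_{2r}(e)$. We test the equation for $g$ with $\chi u$. Denoting by a tilde the average over the two ends of an edge, we obtain
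\[
\nabla u(e)=\sum\chi g\,Hu-\sum\tilde g\,a\nabla\chi\nabla u+\sum\tilde u\,a\nabla\chi\nabla g .
\]
Caccioppoli's inequality bounds the quadratic mean of $\nabla u$ on $B_{2r}(e)$ by $C(r^{-1}\|u\|_\infty+r\|Hu\|_\infty)$. Hence $|\nabla u(e)|\lesssim\mathcal Y_e\,(r^{-1}\|u\|_\infty+r\|Hu\|_\infty)$, where
\[
\mathcal Y_e:=r^{-1}\sum_{B_{2r}(e)}|g|+r^{\frac d2-1}\Big(\sum_{\nabla\chi\ne0}\tilde g^2\Big)^{\frac12}+\sum_{\nabla\chi\ne0}|\nabla g| .
\]
All moments of $\mathcal Y_e$ are bounded uniformly in $L$. By periodicity and a union bound, $\max_e\mathcal Y_e\prec1$. A diagonal argument provides $M$.

\subsection{Proof of Lemma~\ref{lem:mean}}

\step{1} Proof of (i).

\noindent Let $|t|\le\mu$ and $y:=\rho t/(1+t/2\mu)$. Then $\cN_K(y)$ is the number of eigenvalues of $bT^{-1}b$ above $(2\mu+t)^{-1}$. By the Birman--Schwinger principle, this is the number of negative eigenvalues of
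\[
T-(2\mu+t)b^2=H-\mu-t+t(1-b^2).
\]
By \eqref{b}, this operator lies between the two operators $(1\pm CM^{-4}|t|/\mu)H-\mu-t$. So $\cN_K(y)$ lies between the numbers $\cN_H(\mu+t\pm CM^{-4}|t|)$. Since $\mu\rho\ge L^c$, for $|y|\le M$ it lies between the numbers $\cN_{\rho(H-\mu)}(y\pm CM^{-3})$.

\step{2} A weighted estimate.

\noindent Let $\psi$ be a real function with periodic gradient and $|\nabla\psi|\le c\sqrt\mu$, for $c$ small. Conjugation by $e^\psi$ preserves $\cH_\theta$. It changes the Hermitian part of $H$ by $O(c^2\mu)$ in norm, and it changes $b^2$ by $O(cM^{-2})$. By \eqref{T},
\begin{equation}\label{CT}
\re(u,e^\psi Te^{-\psi}u)\gtrsim\|\nabla u\|^2+\mu\|u\|^2 .
\end{equation}
We apply this with $\psi$ linear. For $|\im\zeta|<c$, the equation $Tu_\zeta=be^{ik\zeta\cdot x}$ then has a unique solution of the form $e^{ik\zeta\cdot x}\times$periodic, and it is holomorphic in $\zeta$. The periodic factor is stationary, so \eqref{CT} yields, for the edges $e$ at the origin,
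\begin{equation}\label{u}
\mu^2\ex{|u_\zeta(0)|^2}+\mu\ex{|\nabla u_\zeta(e)|^2}\lesssim1 .
\end{equation}

\step{3} Proof of (ii).

\noindent By stationarity, $\ex{bT^{-1}b}e_\zeta=q(\zeta)e_\zeta$ with $q(\zeta):=\hat b(\zeta)\ex{u_\zeta(0)}$. For real $\zeta$ this symbol is real and even, because the operator is real and symmetric. By \eqref{u}, $\mu q$ is holomorphic and bounded in the strip. By \eqref{T} and ellipticity, $\mu q(\zeta)\lesssim(1+|\zeta|^2)^{-1}$ on $[-\frac\pi k,\frac\pi k)^d$. This gives $D=\kappa(\frac1{2\mu}-q)\ge\mu\rho$ for $|\zeta|\ge C$.

Let $X_t$ be the random walk with generator $-H$, started at $0$. By \eqref{T}, for fixed real $\zeta$,
\[
\mu q(\zeta)=\int_0^\infty e^{-t}\big\langle\mathrm E\,e^{ik\zeta\cdot X_{t/\mu}}\big\rangle\,dt+o(1).
\]
Until it leaves the cube of side $L/2$ centered at the origin, $X$ has the law of the walk in the i.i.d.\ medium on $\Z^d$. The latter satisfies the annealed invariance principle with limit generator $\ah\triangle$ \cite{KV}. Since $\mu^{-1}\ll L^2$, we obtain $\mu q(\zeta)\to(1+\zeta\cdot\zeta)^{-1}$. By Vitali's theorem the convergence is locally uniform in the strip. The claim follows with $\Phi:=(\mu q)^{-1}-2$.

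\subsection{Proof of Lemma~\ref{lem:fluct}}

\step{1} Proof of (i).

\noindent Let $\partial u:=\nabla u(e)$ and $T':=T+t\partial^*\partial$. Then $T'^{-1}=T^{-1}-t\beta T^{-1}\partial^*\partial T^{-1}$, where
\[
\beta^{-1}=1+t\,\partial T^{-1}\partial^*=\det(T'T^{-1})>0,\qquad\beta=1-t\,\partial T'^{-1}\partial^* .
\]
Since $T,T'\gtrsim\nabla^*\nabla$, both $\beta$ and $\beta^{-1}$ are bounded. The bound on $\sum_e|r_e^*f|^2$ is the energy estimate.

Let $\mathcal G:=(H+\mu)^{-1}$, and consider operator norms on $\ell^\infty(\Z^d)$. By the maximum principle, $\|\mathcal G\|\le\mu^{-1}$ and $\|H\mathcal G\|\le2$. On the good event of Lemma~\ref{lem:lip} we thus have $\|\nabla\mathcal G\|\le3M\mu^{-1/2}$. By \eqref{b}, $\|2\mu(1-b^2)\mathcal G\|\lesssim M^{-1}$. The Neumann series $T^{-1}=\mathcal G\sum_{j\ge0}(2\mu(1-b^2)\mathcal G)^j$ then gives $\|\nabla T^{-1}\|\lesssim M\mu^{-1/2}$.

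\step{2} Proof of (ii) and (iii).

\noindent We apply \eqref{ES}. By (i) and \eqref{scal}, the variance proxy for (ii) is bounded by
\[
C\kappa^2\sum_e|r_e^*f|^2|r_e^*g|^2\prec\kappa^2\mu^{-2}\|f\|^2\|bg\|_\infty^2\sim nL^d\|f\|^2\|bg\|_\infty^2 .
\]
For (iii) it is bounded by $C\kappa^2\max_e\|Ar_e\|^2\sum_eAr_er_e^*A$. By (i),
\[
\|Ar_e\|^2=\sum_\zeta A_\zeta^2|r_e^*e_\zeta|^2\prec\mu^{-1}L^{-d}\sum_\zeta A_\zeta^2\hat b(\zeta)^2,\qquad\Big\|\sum_eAr_er_e^*A\Big\|\lesssim\mu^{-1}\|A\|^2 .
\]

\step{3} Proof of (iv).

\noindent We use \eqref{CT} with $\psi=c\sqrt\mu\,\mathrm{dist}_\T(\cdot,U)$. It shows that the $\ell^2$ norm of $\nabla T^{-1}bf$ at distance larger than $\ell$ from $U$ is $\lesssim e^{-cM}\mu^{-1/2}\|f\|$. We conclude with $M\ge(\log L)^2$ and the identity $T^{-1}-T'^{-1}=T^{-1}\nabla^*(a'-a)\nabla T'^{-1}$.

\subsection{Proof of Lemma~\ref{lem:var}}

\step{1} Proof of (i).

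\noindent The first bound is Lemma~\ref{lem:fluct}(ii). The field $w(x):=e^{-ik\zeta'\cdot x}(We_{\zeta'})(x)$ is periodic, stationary, and centered, and
\[
s(\zeta,\zeta')=\sum_{x\in\T}e^{-ik(\zeta-\zeta')\cdot x}\ex{w(x)\bar w(0)} .
\]
By Lemma~\ref{lem:fluct}(iv), the terms with $\mathrm{dist}_\T(x,0)>3\ell$ are $O(L^{-\infty})$. Up to this error, $s(\cdot,\zeta')$ is a trigonometric polynomial of degree $O(\ell)$ in $k\zeta$, with $\ell\ll L$. It is therefore reproduced by discrete convolution with the Fourier transform of a smooth cut-off at scale $\ell$. This gives Bernstein's inequality
\[
|s(\zeta,\zeta')-s(\tilde\zeta,\zeta')|\lesssim k\ell\,|\zeta-\tilde\zeta|\max_{\cL_\theta}s(\cdot,\zeta')+O(L^{-\infty}).
\]
The claim follows since $k\ell\sim M$ and the points of $\cL_\theta$ are $h$-separated.

\step{2} Proof of (ii).

\noindent Choose $i$ with $|\zeta_i|\ge|\zeta|/\sqrt d$, and let $e$ be the edge from the origin in direction $i$. Let $t$ be the increment of $a(e)$ under resampling. With $\beta$ as in Lemma~\ref{lem:fluct}(i), set $\varpi:=\ex{t^2\beta\,|\,a}$. Since the law of $a(e)$ is not a Dirac mass, $\varpi\sim1$. By Lemma~\ref{lem:fluct}(i),
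\[
\mathrm{Cov}(W_{\zeta\zeta'},a(e))=\tfrac12\kappa L^{-d}\big\langle\varpi\,\overline{\nabla u_\zeta(e)}\,\nabla u_{\zeta'}(e)\big\rangle .
\]
By stationarity, this covariance has the same modulus for the $L^d$ edges parallel to $e$. Bessel's inequality and \eqref{scal} yield $s(\zeta,\zeta')\ge n|g_\zeta(\zeta')|^2$, where
\[
g_\zeta(\zeta'):=c\mu\big\langle\varpi\,\overline{\nabla u_\zeta(e)}\,\nabla u_{\zeta'}(e)\big\rangle .
\]
By \eqref{u}, $g_\zeta$ is holomorphic and bounded in the strip. Finally, by Jensen's inequality and $\mu\ex{u_\zeta(0)}\sim1$,
\[
g_\zeta(\zeta)\gtrsim\mu|\ex{\nabla u_\zeta(e)}|^2=\mu\,|e^{ik\zeta_i}-1|^2\,|\ex{u_\zeta(0)}|^2\gtrsim1 .
\]

\subsection{Proof of Lemma~\ref{lem:theta}}

In this proof, probabilities and means refer to the uniform measure in $\theta$. The mean number of points of $h(\Z^d+\theta)$ in a set $U$ is $h^{-d}|U|$. By Lemma~\ref{lem:mean}, $\Phi$ is even and converges to $|\zeta|^2-1$ locally uniformly with all derivatives. For $\delta_0(d)$ small, $N^Ch\to0$ for each of the dimensional constants $C$ below.

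\step{1} Proof of (i).

\noindent The mean of the sum is $h^{-d}\int\hat b^2/(|D|+1)$. A neighborhood of the unit sphere contributes $O(\log L)$ by the coarea formula. Elsewhere $|D|\gtrsim h^{-d}$, so the contribution is $O(M^{2d})$ by \eqref{b}. We conclude by Markov's inequality.

\step{2} Proof of (ii).

\noindent It suffices to treat dyadic $\eta$. Let $\e:=n^{-c}$ with $c$ small, and let $\{\psi_\alpha\}$ be a smooth partition of unity at scale $\e$ in the variables $(\zeta,t/\eta)$. Only $O(\e^{-d-1})$ of these functions matter. Replacing $f$ by a constant on the support of each $\psi_\alpha$ costs $\prec\e\eta$, by (i). It remains to estimate the sums over $h(\Z^d+\theta)$ of the functions $F_\alpha(\zeta):=\psi_\alpha(\zeta,D(\zeta)/\eta)$.

By the coarea formula, the mean of such a sum is $\iint\psi_\alpha(\zeta,t/\eta)\,d\nu\,dt+O(\e^{-1}\eta^2h^d)$. To bound its variance, set $w:=\eta h^d\le h$. The function $F_\alpha$ is a superposition, over a layer of thickness $O(w)$, of smooth measures on the level surfaces of $D$. These surfaces have uniformly positive curvature. The same representation holds for $w\nabla F_\alpha$. Stationary phase \cite[Chapter~VIII]{St} thus gives
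\[
|\hat F_\alpha(x)|\lesssim\e^{-C}w\,|x|^{-\frac{d-1}2}(1+w|x|)^{-1}.
\]
By Parseval's identity in $\theta$, the variance is
\[
h^{-2d}\sum_{m\ne0}\Big|\hat F_\alpha\Big(\frac{2\pi m}h\Big)\Big|^2\lesssim\e^{-C}h^{-2d}w^2\sum_{m\ne0}\Big(\frac h{|m|}\Big)^{d-1}\Big(1+\frac{w|m|}h\Big)^{-2}\lesssim\e^{-C}\eta .
\]
The sum over $\alpha$ of the absolute errors therefore has mean $\lesssim\e^{-C}\eta^{1/2}\le n^{-1/4}\eta$, if $c$ is small. It exceeds $n^{-1/8}\eta$ with probability $O(n^{-1/8})$. A union bound over the dyadic $\eta$ proves (ii).

\step{3} Geometry of resonant parallelograms.

\noindent Now let $w:=CNh^d$, so that $|\Phi|\le w$ on $J$, and let $r:=N^{-4}$. If (iii) fails, then $J$ contains four points $x\pm p\pm p'$ with $p,p'\in\frac h2\Z^d\setminus\{0\}$ and $x\in h(\theta+\frac12\Z^d)$. We show that this has probability $o(1)$.

We repeatedly use the following consequence of the implicit function theorem. Let $f_1,\dots,f_m$ be bounded in $C^2$ on a bounded region of $\R^l$. Let $Z$ be a subset of $\bigcap_i\{|f_i|\le t_i\}$ on which the gradients are almost orthogonal and have length at least $\gamma$. Then for each ball $B_R$ with $R\le c\gamma$,
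\begin{equation}\label{vol}
|Z\cap B_R|\lesssim R^{l-m}\prod_i(t_i/\gamma),\qquad\text{and hence}\qquad|Z|\lesssim\gamma^{-C}\prod_it_i .
\end{equation}

With probability $1-O(r^d)$, the distance from $\theta$ to $\frac12\Z^d$ is at least $r$, so that $|x|\ge rh$. Next let $y\in h\Z^d$ with $0<|y|\le r$. We apply \eqref{vol} to $\Phi(\zeta)$ and $(\Phi(\zeta+y)-\Phi(\zeta))/|y|$, whose gradients are close to $2\zeta$ and $2y/|y|$. The set where $|\Phi(\zeta)|,|\Phi(\zeta+y)|\le w$ then has measure $\lesssim w^2/|y|$. So the mean number of pairs in $J$ at distance at most $r$ is $\lesssim N^2r^{d-1}\to0$. We may thus assume $|p|,|p'|\ge r/2$.

Let $f_0,\dots,f_3$ be the averages of $\Phi(x+\alpha p+\beta p')$ over the signs $\alpha,\beta$, with weights $1,\alpha,\beta,\alpha\beta$. A parallelogram in $J$ satisfies $|f_i|\le w$ for all $i$. Since $\Phi$ is even, each $f_i$ has in each of the vectors $x,p,p'$ the same parity as its counterpart for $|\zeta|^2-1$. It follows that
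\begin{gather*}
f_0=|x|^2+|p|^2+|p'|^2-1+o(1),\qquad f_1=2x\cdot p+o(|x||p|),\\
f_2=2x\cdot p'+o(|x||p'|),\qquad f_3=2p\cdot p'+o(|p||p'|).
\end{gather*}
It also follows that $\nabla_xf_0=2x+o(|x|)$, $\nabla_xf_1=2p+o(|p|)$, $\nabla_pf_1=2x+o(|x|)$, $\nabla_{p'}f_1=o(|x||p|)$, and likewise for the other derivatives. Since $w\ll r^2h$, the vectors $x,p,p'$ are pairwise almost orthogonal. For $d=2$ this is impossible, and (iii) is proved.

\step{4} Proof of (iii) for $d\ge3$.

\noindent We first exclude $|x|\le r$. Let $u:=p+p'\in\frac h2\Z^d$ and $|x|\sim\gamma$, where $\gamma\in[rh,r]$ is dyadic. The conditions $|\Phi(u\pm x)|\le w$ force $|\Phi(u)|\lesssim\gamma^2+w$. This leaves $O(h^{-d}(\gamma^2+h))$ choices of $u$. For fixed $u$, the even and odd parts of $x\mapsto\Phi(u+x)$ have the almost orthogonal gradients $2x+o(\gamma)$ and $2u+o(1)$. After rescaling $x$ by $\gamma$, \eqref{vol} shows that the admissible $x$ have measure $\lesssim\gamma^{d-3}w^2$. The mean number of pairs $(x,u)$ is therefore
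\[
\lesssim N^2\sum_\gamma\gamma^{d-3}(\gamma^2+h)\lesssim N^2(r^2+h\log L)\to0 .
\]

It remains to treat $|x|,|p|,|p'|\ge r/2$. Divide the $x$-space into cubes of side $h$. A triple (cube, $p$, $p'$) can contribute only if $\max_i|f_i|\lesssim h$ on its $h$-neighborhood in $\R^{3d}$. There $x,p,p'$ are almost orthogonal, since $h\ll r^2$. The gradients of $f_0,\dots,f_3$ are, up to a small relative error,
\[
2(x,p,p'),\qquad2(p,x,0),\qquad2(p',0,x),\qquad2(0,p',p).
\]
They are almost orthogonal and have length $\gtrsim r$. By \eqref{vol}, at most $r^{-C}h^{4-3d}$ triples contribute.

For each such triple we apply \eqref{vol} to $f_0,f_1,f_2$ as functions of $x$ alone. Their gradients are close to $2x,2p,2p'$, so the admissible $x$ in the cube have measure $\lesssim h^{d-3}(w/r)^3$. The mean number of parallelograms is thus
\[
\lesssim h^{-d}\cdot r^{-C}h^{4-3d}\cdot h^{d-3}w^3\lesssim r^{-C}N^3h\to0 .
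\]
This completes the proof.

\end{document}
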